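# Pattern avoidance in integer partitions and the differential independence of q-zeta values

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the enumeration problem for the Bloom–Saracino containment order on integer partitions. We give a closed formula for every single pattern and a computable normal form for every set of patterns. The generating function of a proper pattern class is either rational or satisfies no algebraic differential equation. For single patterns we determine which case occurs, proving a strong form of a conjecture of Bloom and McNew. The main tool is a theorem of independent interest: the odd q-zeta values and all their derivatives are algebraically independent over $\mathbb C(q,E_2,E_4,E_6)$. This solves a problem of Zudilin and proves a conjecture of P. and S. Chowla. A related argument proves their companion conjecture on $\sum q^{n^k}$.

## 1. Introduction

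A partition $\lambda$ *contains* $\mu$ if deleting rows and columns from the Ferrers board of $\lambda$ can produce $\mu$. A *class* is a nonempty set of partitions closed downwards under containment. It is *proper* if it omits some partition. We write
$$A_{\mathcal C}(q)=\sum_{\lambda\in\mathcal C}q^{|\lambda|},$$
and $A_\mu$ when $\mathcal C=\mathrm{Av}(\mu)$ is the class of partitions avoiding a nonempty partition $\mu$.

A function $f$ is *differentially algebraic* if $P(q,f,f',\dots,f^{(n)})=0$ for some nonzero polynomial $P$. Equivalently, $f$ and its derivatives generate a field of finite transcendence degree. Otherwise $f$ is *differentially transcendental*. Throughout, $D=q\,d/dq$, $e(x)=e^{2\pi ix}$ and $(z)_m=\prod_{0\le i<m}(1-zq^i)$.

### 1.1 Previous results

Bloom and Saracino [1, 2] proved that $A_\mu=A_\tau$ if and only if $\mu$ and $\tau$ are rook equivalent, that is, the multisets $\{\mu_i+i\}$ and $\{\tau_i+i\}$ agree. Every rook class contains exactly one *strict* partition, meaning one with distinct parts [4].

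Bloom and McNew [3] studied $A_\mu$ itself for strict $\mu$. They found the leading asymptotics of its coefficients. They proved that $A_\mu$ is rational if no two parts of $\mu$ differ by 1, and is not algebraic if the two *largest* parts differ by 1. They conjectured that it is not algebraic whenever *any* two parts differ by 1. I know of no general results for sets of patterns.

These questions turn out to be governed by the *q-zeta values*
$$G_k(q)=\sum_{m,n\ge1}m^{k-1}q^{mn}\qquad(k\ge1).$$
For even $k$, the function $G_k$ and all $D^jG_k$ are polynomials in
$$E_2=1-24G_2,\qquad E_4=1+240G_4,\qquad E_6=1-504G_6.$$
Mahler [6] proved that $q,E_2,E_4,E_6$ are algebraically independent.

Much less was known for odd $k$. Zudilin [7, Problem 2; 8, §5] asked for a proof that $G_2,G_4,G_6,G_1,G_3,G_5,\dots$ are algebraically independent over $\mathbb C(q)$. Pupyrev [9] proved linear independence and partial results on algebraic independence; see also [10].

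P. and S. Chowla [11] conjectured that $\sum n^aq^n/(1-q^n)$ is differentially transcendental for even $a$. They conjectured the same for $\sum q^{n^k}$ with $k\ge3$. The case of cubes is also a conjecture in Pak's survey [12, §2.1].

### 1.2 New results

**Theorem 1.** Let $\mu$ have at most $h$ parts, and put $d_i=\mu_i+i-h$. For $0<|q|<1$,
$$A_\mu(q)=-\frac1{(q)_\infty}\sum_{z_0\ne0}\ \operatorname*{Res}_{z=z_0}\ \frac{(z)_\infty}{z\prod_{i=1}^h(1-zq^{-d_i})}.$$

The formula depends only on the multiset $\{\mu_i+i\}$, so it contains the main theorem of [1].

Put $x_m=q^m/(1-q^m)$, $M_0=1$, and
$$M_j=\sum_{m_1>\dots>m_j\ge1}x_{m_1}\cdots x_{m_j}.$$
This is MacMahon's series [5] for partitions with exactly $j$ different part sizes.

**Theorem 2.** Let $\mathcal C$ be a proper class.

**(a)** There is a unique expression $A_{\mathcal C}=\sum_{j=0}^{\ell}R_jM_j$ with $R_j\in\mathbb Q(q)$ and $R_\ell\neq0$. It is computable from any finite list of forbidden patterns defining $\mathcal C$. In particular, Wilf equivalence of finite sets of patterns is decidable. We call $\ell$ the *degree* of $\mathcal C$.

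**(b)** If $\ell=0$, then $A_{\mathcal C}$ is rational. If $\ell\ge1$, then $A_{\mathcal C}$ is differentially transcendental and has the unit circle as a natural boundary.

**(c)** The number of $\lambda\in\mathcal C$ with $|\lambda|\le n$ is asymptotic to $Cn^a(\log n)^b$, for some $C>0$ and integers $a,b\ge0$.

Thus Euler's product $1/(q)_\infty$ is the only generating function of a class that is differentially algebraic but not rational.

**Theorem 3.** Let $\mu$ be a nonempty strict partition. Let $r$ be the length of the longest run of consecutive integers among its parts. Then $\mathrm{Av}(\mu)$ has degree $r-1$. Hence the Bloom–McNew conjecture holds, with "not algebraic" strengthened to "differentially transcendental".

Theorem 2(b) rests on the following result.

**Theorem 4.** The functions $q,E_2,E_4,E_6$ and $D^jG_k$, for all odd $k\ge1$ and all $j\ge0$, are algebraically independent over $\mathbb C$.

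The case $j=0$ solves Zudilin's problem. The first Chowla conjecture also follows. Indeed, $Y_a=\sum n^aq^n/(1-q^n)$ equals $G_{a+1}$ for $a\ge0$, and $D^{-a}Y_a=G_{1-a}$ for $a<0$. Since $D\log\prod(1-q^n)^{-n}=G_3$, the generating function of plane partitions is differentially transcendental too.

The proof shows that the behaviour of these functions near the unit circle is too varied to be constrained by a polynomial equation. The same principle proves the second Chowla conjecture, of which I know no earlier proof.

**Theorem 5.** For every integer $k\ge3$, the series $\sum_{n\ge1}q^{n^k}$ is differentially transcendental.

## 2. Proof of Theorem 1

Encode a partition by its boundary path, read from southwest to northeast as a word in $\mathsf E$ and $\mathsf N$. Each $\mathsf E$ is a column, whose length is the number of later $\mathsf N$'s. Each $\mathsf N$ is a row. Deleting rows and columns deletes letters, so containment of partitions is containment of their words as subsequences.

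Words with exactly $m$ letters $\mathsf N$ that do not end in $\mathsf E$ encode the partitions with at most $m$ parts. Let $c_w(m)$ be the generating function, by weight, of those containing the word $w$. Put $p_w(m)=(q)_m\,c_w(m)$.

Let $m\ge1$. Cutting a word after its first $\mathsf N$ gives $c_{\mathsf Nw}(m)=c_w(m-1)/(1-q^m)$. Cutting after its first letter gives $c_{\mathsf Ew}(m)=q^mc_w(m)+c_{\mathsf Ew}(m-1)$. Hence
$$p_{\mathsf Nw}(m)=p_w(m-1),\qquad p_{\mathsf Ew}(m)=q^mp_w(m)+(1-q^m)\,p_{\mathsf Ew}(m-1).\tag{1}$$
Also $p_\emptyset(m)=1$, and $p_w(0)=0$ for nonempty $w$.

Now let $w$ be empty or end in $\mathsf N$. Define $\phi_w(z)=\prod(1-zq^{-d})^{-1}$, with one factor for each $\mathsf N$ in $w$. Here $d$ is the number of $\mathsf E$'s before that letter minus the number of $\mathsf N$'s before it. We claim that, integrating over a large circle,
$$p_w(m)=\frac1{2\pi i}\oint (z)_m\,\phi_w(z)\,\frac{dz}z.\tag{2}$$

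The right side has the correct initial values, because $\phi_\emptyset=1$ and $\phi_w(\infty)=0$ for nonempty $w$. Next,
$$\phi_{\mathsf Nw}(z)=\frac{\phi_w(qz)}{1-z},\qquad \phi_{\mathsf Ew}(z)=\phi_w(z/q).$$
After rescaling $z$, the two recurrences (1) for the right side reduce to the identities
$$\frac{(z)_m}{1-z}=(qz)_{m-1},\qquad (qz)_m=q^m(z)_m+(1-q^m)(qz)_{m-1}.$$
This proves (2).

Take for $w$ the word of $\mu$, with initial $\mathsf N$'s added until there are $h$ in all. The letter for row $i$ has $d=\mu_i-(h-i)=d_i$. By (1), the added letters do not affect the limit as $m\to\infty$, so $p_w(m)\to1-(q)_\infty A_\mu$. Let $m\to\infty$ in (2). The residue at $z=0$ is 1, and the theorem follows. ∎

## 3. The normal form

Let $\Lambda=\mathbb Z[q,q^{-1},(1-q)^{-1},(1-q^2)^{-1},\dots]$.

**Proposition 6.** If $\mathcal C$ is a proper class, then $A_{\mathcal C}$ is a finite $\Lambda$-linear combination of the $M_j$. Such a combination is computable from a finite list of forbidden patterns.

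*Proof.* Let $U$ be the $\Lambda$-span of the functions $m\mapsto x_m$ and $m\mapsto q^{am}$ for $a\ge1$. It is closed under multiplication by $q^m$, since $q^mx_m=x_m-q^m$.

An *$s$-sum* is a series $\sum f_1(m_1)\cdots f_s(m_s)$ with $f_i\in U$, taken over $m_1>\dots>m_s>m_{s+1}=0$. Each gap $m_i-m_{i+1}$ is restricted to a given finite or cofinite set of positive integers.

By Higman's lemma [13], the subsequence order on words has no infinite antichain. So $\mathcal C$ is defined by finitely many forbidden words, say of length at most $L$. Write the word of a partition as
$$\mathsf E^{a_1}\mathsf N^{b_1}\cdots\mathsf E^{a_s}\mathsf N^{b_s},\qquad a_i,b_i\ge1.$$
Members of $\mathcal C$ have $s<L$, since $(\mathsf{EN})^L$ contains every word of length at most $L$. Membership depends only on the numbers $\min(a_i,L)$ and $\min(b_i,L)$. The weight is $\sum a_im_i$, where $m_i=b_i+\dots+b_s$. Summing over the $a_i$ therefore expresses $A_{\mathcal C}$ as an explicit finite sum of $s$-sums.

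We show by induction that every $s$-sum lies in $\sum_{j\le s}\Lambda M_j$. The case $s=0$ is trivial. By linearity, assume that each $f_i$ is $x_m$ or $q^{am}$, and that each gap is either fixed or unrestricted.

*Case 1: some gap is fixed, say $m_i=m_{i+1}+b$.* If $i=s$, then $f_s(m_s)=f_s(b)\in\Lambda$, and we delete the variable $m_s$. If $i<s$, then
$$f_i(m+b)f_{i+1}(m)=g(m)+\tilde g(m+b)\quad\text{for some }g,\tilde g\in U.$$
When one factor is an exponential, this follows from the closure property of $U$. Otherwise it is the identity
$$x_{m+b}\,x_m=\frac{q^bx_m-x_{m+b}}{1-q^b}.$$
In each of the two resulting sums, one of $m_i,m_{i+1}$ is absent from the summand and determined by the other. Delete it.

Each deletion either removes the first gap or merges the fixed gap with a neighbouring one. In the latter case the neighbour's allowed set is translated by $b$, and stays finite or cofinite. So we obtain $(s-1)$-sums.

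*Case 2: all gaps are unrestricted and some $f_i(m)=q^{am}$.* For all $m_{i-1}>m_{i+1}$, summing over $m_i$ gives
$$\frac{q^{a(m_{i+1}+1)}-q^{am_{i-1}}}{1-q^a},$$
with the second term absent if $i=1$. Absorbing the exponentials into the neighbouring factors gives $(s-1)$-sums.

In the only remaining case, the sum is $M_s$. Every step is effective. ∎

## 4. Proof of Theorem 4

Like Pupyrev [9], we work at roots of unity. The new point is to use the entire asymptotic series. We prove that its coefficients satisfy no polynomial relation as the root of unity varies.

### 4.1 Expansions at roots of unity

The computations in this subsection are of a classical kind, going back to Wigert and Estermann. Let $a/c$ be a reduced fraction with $c\ge1$. Put $\omega=e(a/c)$ and $\xi=-d/c$, where $ad\equiv1\pmod c$. Only $\xi$ modulo 1 will matter. In terms of the Hurwitz zeta function, define
$$Z_k(s)=\sum_{m,n\ge1}\frac{m^{k-1}\omega^{mn}}{(mn)^s}=c^{k-1-2s}\sum_{u,v=1}^c\omega^{uv}\,\zeta\!\left(s-k+1,\tfrac uc\right)\zeta\!\left(s,\tfrac vc\right).\tag{3}$$

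**Lemma 7.** As $t\to0^+$,
$$G_k(\omega e^{-t})\sim\Pi_k(c,t)+g_k(t),\qquad g_k(t)=\sum_{r\ge0}Z_k(-r)\frac{(-t)^r}{r!}.$$
Here, with $\gamma$ Euler's constant,
$$\Pi_1=\frac{\gamma-\log(c^2t)}{ct},\qquad \Pi_k=\frac{(k-1)!\,\zeta(k)}{(ct)^k}+\frac{\zeta(2-k)\,c^{k-2}}t\quad(k\ge2).$$
The expansion may be differentiated term by term any number of times.

*Proof.* We have
$$G_k(\omega e^{-t})=\frac1{2\pi i}\int_{\operatorname{Re}s=k+1}\Gamma(s)Z_k(s)t^{-s}\,ds.$$
In vertical strips, $Z_k$ grows polynomially and $\Gamma$ decays exponentially. So we may move the contour to the left and differentiate under the integral. The poles of $\Gamma$ give $g_k$.

The remaining poles are at $s=k$ and $s=1$. Each Hurwitz function has residue 1 at its pole. The sum $\sum_u\omega^{uv}$ equals $c$ for $v=c$ and 0 otherwise, and symmetrically in $u,v$. This gives $\Pi_k$ for $k\ge2$. For $k=1$ it gives
$$Z_1(s)=c^{1-2s}\big((s-1)^{-2}+2\gamma(s-1)^{-1}+O(1)\big),$$
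and hence $\Pi_1$. ∎

Let $B_n$ be the Bernoulli polynomials and $\{x\}\in[0,1)$ the fractional part. Put $\bar B_n(x)=B_n(\{x\})$, except that $\bar B_1=0$ at integers.

**Lemma 8.** Let $k$ be odd and $r\ge0$. If $k+r\ge2$, then
$$Z_k(-r)=\kappa_{k,r}\,c^{k+2r}f_{k,r}(\xi),\qquad f_{k,r}(\xi)=\sum_{h\ge1}\frac{\bar B_{r+1}(h\xi)}{h^{k+r}},$$
where $\kappa_{k,r}\neq0$ does not depend on $a/c$. Moreover $Z_1(0)=icy/\pi$, where
$$y=\sum_{1\le h<c/2}\frac{\bar B_1(h\xi)}h+O(1)$$
with an absolute implied constant.

*Proof.* Put $n=k+r$. Since $\zeta(1-n,x)=-B_n(x)/n$, equation (3) gives
$$Z_k(-r)=\frac{c^{k-1+2r}}{n(r+1)}\sum_{u,v=1}^c\omega^{uv}B_n(u/c)\,B_{r+1}(v/c).$$
For $n\ge2$, insert the absolutely convergent series
$$B_n(x)=-\frac{n!}{(2\pi i)^n}\sum_{h\ne0}\frac{e(hx)}{h^n}\qquad(0\le x\le1).$$
The sum over $u$ gives a factor $c$ and forces $av+h\equiv0\pmod c$, that is, $v/c\equiv h\xi\pmod1$. Since $k$ is odd, the terms $h$ and $-h$ combine to $2\bar B_{r+1}(h\xi)/h^n$. (When $r=0$ and $c\mid h$ they cancel, in agreement with our convention.) This proves the first formula, with $\kappa_{k,r}=-2(n-1)!/((r+1)(2\pi i)^n)$.

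Now let $(k,r)=(1,0)$. The terms with $v=c$ contribute $1/4$. For $v<c$ and $h\equiv-av\pmod c$,
$$\sum_{u=1}^c\omega^{uv}B_1(u/c)=\frac1{1-e(h/c)}=\frac12+\frac i2\cot\frac{\pi h}c.$$
Pairing $h$ with $c-h$ gives
$$Z_1(0)=\frac14+i\sum_{1\le h<c/2}\bar B_1(h\xi)\cot\frac{\pi h}c.$$
Finally, $\cot(\pi h/c)=c/(\pi h)+O(1)$ in this range. ∎

### 4.2 Independence of the limiting functions

For $k$ odd, $r\ge0$ and $k+r\ge2$, define the Davenport-type series
$$F_{k,r}(x)=\sum_{h\ge1}\frac{B_{r+1}(\{hx\})}{h^{k+r}}.$$
By uniform convergence, $F_{k,r}$ is bounded and right-continuous, and $F_{k,r}(x)$ is the right-hand limit of $f_{k,r}$ at $x$. For $r\ge1$ it is continuous.

If $\beta$ is rational with denominator $v$, the periodic sequence $\{h\beta\}-\frac12$ has mean $-1/(2v)$. Hence
$$\sum_{h\le H}\frac{\{h\beta\}-\frac12}h=-\frac{\log H}{2v}+O_\beta(1).\tag{4}$$

**Lemma 9.** No nonzero polynomial $Q$ in variables $X_{k,r}$ satisfies $Q(F(x))=0$ for all rational $x$, where $F=(F_{k,r})$.

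*Proof.* Call such a polynomial a *relation*. By right-continuity, a relation holds for all real $x$. Suppose $Q$ is a relation of least total degree. It is not constant.

Give $X_{k,r}$ the *level* $r$ if $k\ge3$, and $r-1$ if $k=1$. A variable of positive level has $r\ge1$ and $k+r\ge3$. The $h$th term of $F_{k,r}$ then has Lipschitz constant $O(h^{-2})$. So $F_{k,r}$ is Lipschitz and has right derivative $(r+1)F_{k,r-1}$ everywhere.

Suppose the lowest level occurring in $Q$ is $n\ge1$. Taking right derivatives shows that
$$Q'=\sum_{k,r}(r+1)X_{k,r-1}\frac{\partial Q}{\partial X_{k,r}}$$
also vanishes on $F$. If $X_{k,r}$ has level $n$ and occurs in $Q$, then $\partial Q'/\partial X_{k,r-1}=(r+1)\,\partial Q/\partial X_{k,r}\ne0$. So $Q'$ is a relation of no greater degree, with lowest level $n-1$. We may therefore assume that $Q$ involves a variable of level 0.

*Case 1: $Q$ involves some $X_{k,0}$.* Take the least such $k$, and put $Q_1=\partial Q/\partial X_{k,0}$. At a rational $\beta$ with denominator $v$, each $F_{k',0}$ jumps by $-\zeta(k')v^{-k'}$, and the other functions are continuous. The polynomial $Q$ vanishes both at $F(\beta)$ and at the left limit $F(\beta^-)$. Taylor's formula gives
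$$0=\zeta(k)v^{-k}Q_1(F(\beta))+O(v^{-k-1}),$$
uniformly in $\beta$. Let $\beta$ decrease strictly to any given $x$. Then $v\to\infty$, so $Q_1(F(x))=0$. Thus $Q_1$ is a relation of smaller degree, a contradiction.

*Case 2: the only variable of level 0 in $Q$ is $X_{1,1}$.* Put $Q_1=\partial Q/\partial X_{1,1}$. Fix a rational $\beta$ with denominator $v$, and let $\delta\to0^+$. For $h<1/(v\delta)$ we have $\{h(\beta+\delta)\}=\{h\beta\}+h\delta$, so
$$B_2(\{h(\beta+\delta)\})-B_2(\{h\beta\})=2h\delta\left(\{h\beta\}-\tfrac12\right)+h^2\delta^2.$$
The remaining $h$ contribute $O(\delta)$ to $F_{1,1}$. By (4),
$$F_{1,1}(\beta+\delta)-F_{1,1}(\beta)=-\frac\delta v\log\frac1\delta+O(\delta).$$
All other functions occurring in $Q$ are Lipschitz. Hence
$$0=Q(F(\beta+\delta))-Q(F(\beta))=-Q_1(F(\beta))\,\frac\delta v\log\frac1\delta+O(\delta).$$
So $Q_1(F(\beta))=0$ for every rational $\beta$, again contradicting minimality. ∎

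### 4.3 Independence of the asymptotic coefficients

**Proposition 10.** No nonzero polynomial in $\omega$, $c$ and the numbers $Z_k(-r)$, with $k$ odd and $r\ge0$, vanishes for all reduced fractions $a/c$.

*Proof.* By Lemma 8, such a polynomial gives a nonzero polynomial $Q$ with
$$Q\big(\omega,c,y,(f_{k,r}(\xi))\big)=0\quad\text{for all }a/c.\tag{5}$$

Fix rationals $\alpha,\beta$ with denominators $u,v$. Choose $U,V\in SL_2(\mathbb Z)$ with $U\infty=\alpha$ and $V\infty=\beta$, having bottom rows $(u,u')$ and $(v,v')$. For large $n$ put
$$\begin{pmatrix}a_n&b_n\\c_n&d_n\end{pmatrix}=\pm\,U\begin{pmatrix}1&n\\0&1\end{pmatrix}V^{-1},\qquad c_n>0.$$
Then $c_n\sim uvn$, and $a_n/c_n=U(n-v'/v)\to\alpha$. Since $V(z)=\beta-1/(v(vz+v'))$, we also have
$$\xi_n=-d_n/c_n=V(-n-u'/u)=\beta+\delta_n,\qquad \delta_n\sim\frac1{v^2n}.$$
Thus $\omega_n\to e(\alpha)$ and $f_{k,r}(\xi_n)\to F_{k,r}(\beta)$.

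Choose $\varepsilon\in(0,\frac12)$ with $\varepsilon c_n\delta_n<1/v$ for all large $n$. For $h\le\varepsilon c_n$ we have $\bar B_1(h\xi_n)=\{h\beta\}-\frac12+h\delta_n$. The terms with $\varepsilon c_n<h<c_n/2$ contribute $O(1)$ to $y_n$. By (4),
$$y_n=-\frac{\log c_n}{2v}+O(1).$$
So $|y_n|\to\infty$, but more slowly than any power of $c_n$.

View $Q$ as a polynomial in $c$ and $y$. Let $c^iy^jQ_0(\omega,X)$ be its nonzero term with $(i,j)$ lexicographically greatest. Divide (5) by $c_n^iy_n^j$ and let $n\to\infty$. We obtain
$$Q_0(e(\alpha),F(\beta))=0\quad\text{for all }\alpha,\beta\in\mathbb Q.$$
There are infinitely many values $e(\alpha)$, so for some $\alpha$ the polynomial $Q_0(e(\alpha),X)$ is nonzero. This contradicts Lemma 9. ∎

### 4.4 Conclusion of the proof

Suppose a nonzero polynomial $P(Y_0,Y_2,Y_4,Y_6,(X_{k,j}))$ satisfies
$$P\big(q,E_2,E_4,E_6,(D^jG_k)\big)=0.\tag{6}$$
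The function $E_4^3-E_6^2$ is not identically zero. Cancelling factors, we may assume that $Y_4^3-Y_6^2$ does not divide $P$.

Put $q=\omega e^{-t}$, so that $D=-\partial_t$, and let $w=-(2\pi/(ct))^2$. The modular transformation laws give
$$E_2=w+12/t,\qquad E_4=w^2,\qquad E_6=w^3,$$
up to exponentially small errors as $t\to0^+$.

Asymptotic expansions are unique and respect sums and products. By Lemma 7, equation (6) therefore gives a formal identity in $\mathbb C((t))[\log t]$ for each $a/c$. In this ring $\log t$ is an indeterminate, so we may replace it by the number $\gamma-2\log c$. This turns each $(-\partial_t)^j\Pi_k$ into a Laurent polynomial $\pi_{k,j}(c,t)$ whose coefficients do not depend on $a/c$. Thus, in $\mathbb C((t))$,
$$P\Big(\omega e^{-t},\ w+\tfrac{12}t,\ w^2,\ w^3,\ \big(\pi_{k,j}(c,t)+(-\partial_t)^jg_k(t)\big)\Big)=0.\tag{7}$$

Each coefficient of a power of $t$ in (7) is a fixed polynomial in $\omega$, $c^{\pm1}$ and finitely many coefficients of the $g_k$. By Proposition 10, it is the zero polynomial. Hence (7) holds for **all** complex $\omega$, all complex $c\neq0$, and all polynomials $g_k$. For such data its left side is holomorphic in $t\ne0$, so it vanishes at every $t\ne0$.

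Fix $c,t\ne0$. By choosing $\omega$ and the polynomials $g_k$, we can give arbitrary values to the arguments $Y_0$ and $X_{k,j}$. As $c$ and $t$ vary, $(w,12/t)$ takes every value in $(\mathbb C^\times)^2$. Therefore $P(Y_0,Y_2,w^2,w^3,X)$ vanishes identically. This means that $Y_4^3-Y_6^2$ divides $P$, a contradiction. ∎

## 5. Proofs of Theorems 2 and 3

**Proof of Theorem 2.** Let $K$ be the differential field generated over $\mathbb C(q)$ by all $G_k$ with $k\ge2$. As a field it is generated over $\mathbb C$ by $q,E_2,E_4,E_6$ and the $D^jG_k$ with $k\ge3$ odd. By Theorem 4, the functions $D^jG_1$ for $j\ge0$ are algebraically independent over $K$.

The power sum
$$\sum_{m\ge1}x_m^n=\sum_{m,a\ge1}\binom{a-1}{n-1}q^{ma}$$
is a rational linear combination of $G_1,\dots,G_n$, and equals $G_1$ when $n=1$. By Newton's identities, $M_j$ is $G_1^j/j!$ plus a combination of products of fewer than $j$ power sums. So $M_j$ is a polynomial of degree exactly $j$ in $G_1$ over $K$. In particular, the $M_j$ are linearly independent over $\mathbb C(q)$. Together with Proposition 6, this proves (a).

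The first statement of (b) is clear. Suppose $\ell\ge1$. Then $A=A_{\mathcal C}$ is a nonconstant polynomial in $G_1$ over $K$. Hence $G_1$ is algebraic over the differential field $K(A,DA,\dots)$, and so are all its derivatives. That field therefore has infinite transcendence degree over $K$, and $A$ is differentially transcendental.

The Pólya–Carlson theorem [14] says that an integer power series converging in the unit disc is either rational or has the unit circle as a natural boundary. This completes (b).

By (a) and Lemma 7 with $\omega=1$, the function $A_{\mathcal C}(e^{-t})$ has an asymptotic expansion in $\mathbb C((t))[\log t]$. Since $A_{\mathcal C}(e^{-t})\ge1$, it is asymptotic to $C't^{-a}\log^b(1/t)$ with $C'>0$ and integers $a,b\ge0$. The coefficients of $A_{\mathcal C}$ are nonnegative, so Karamata's Tauberian theorem gives (c) with $C=C'/a!$. ∎

**Proof of Theorem 3.** Let $h$ be the number of parts of $\mu$. Then $d_1\ge\dots\ge d_h\ge1$, with $d_i=d_{i+1}$ exactly when $\mu_i-\mu_{i+1}=1$. Let $\nu$ run over the distinct values of the $d_i$, with multiplicities $r_\nu$. Then $r=\max_\nu r_\nu$.

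At the pole $q^\nu$ in Theorem 1, substitute $z=q^\nu(1-y)$ and use
$$\frac{(q(1-y))_\infty}{(q)_\infty}=\prod_{m\ge1}(1+yx_m)=\sum_{j\ge0}M_jy^j.$$
This gives the normal form explicitly:
$$A_\mu=\sum_\nu\,[y^{r_\nu-1}]\ \frac{\sum_jM_jy^j}{(1-y)\prod_{i=1}^{\nu-1}\big(1-q^i(1-y)\big)\prod_{\nu'\ne\nu}\big(1-q^{\nu-\nu'}(1-y)\big)^{r_{\nu'}}}.\tag{8}$$
No $M_j$ with $j\ge r$ occurs. The coefficient of $M_{r-1}$ is
$$\sum_{\nu:\ r_\nu=r}\ \frac1{(q)_{\nu-1}\prod_{\nu'\ne\nu}(1-q^{\nu-\nu'})^{r_{\nu'}}}.$$
The term indexed by $\nu$ vanishes at $q=0$ to order exactly $\sum_{\nu'>\nu}r_{\nu'}(\nu'-\nu)$. These orders strictly decrease as $\nu$ increases through the values of the $d_i$. So the terms cannot cancel, and the degree is $r-1$. ∎

**Example.** The smallest strict pattern covered by neither criterion of [3] is $(4,2,1)$. Here $(d_i)=(2,1,1)$, and (8) gives
$$A_{(4,2,1)}=\frac1{(1-q)^3}-\frac q{1-q}\Big(G_1+1+\frac1{1-q}\Big).$$
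So for $n\ge1$, exactly $\binom{n+1}2-\sum_{m<n}\sigma_0(m)$ partitions of $n$ avoid $(4,2,1)$, where $\sigma_0$ counts divisors. The values begin $1,2,3,5,7,11,14$, as they must.

## 6. Proof of Theorem 5

This section is independent of the others. We apply van der Corput's transformation along a path tangent to the unit circle. The last step adapts the idea behind Ostrowski's theorem on differentially algebraic Dirichlet series [15].

Suppose $\theta=\sum_{n\ge1}q^{n^k}$ is differentially algebraic. Its derivatives generate a field of finite transcendence degree over $\mathbb C$. So $P(D\theta,\dots,D^J\theta)=0$ for some $J$ and some nonconstant $P\in\mathbb C[X_1,\dots,X_J]$.

**Step 1: Poisson summation.** For real $T\ge1$ put $q_T=e(T^{1-k}/k)\exp(-T^{-k})$. Fix $j\ge1$. Let $g(x)=x^{kj}e^{-x^k}$ for $x\ge0$, and $g(x)=0$ for $x<0$. This function is $C^2$ and decays rapidly together with its derivatives. Put $\varphi_h(x)=x^k/k-hx$. Poisson summation gives
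$$D^j\theta(q_T)=T^{kj+1}\sum_{h\in\mathbb Z}I_h(T),\qquad I_h(T)=\int_0^\infty g(x)\,e(T\varphi_h(x))\,dx.$$

We claim that $\sqrt T\,I_h(T)=O(h^{-2})$ for $h\ne0$, uniformly in $T\ge1$. Put $x_h=|h|^{1/(k-1)}$. Fix a smooth function $\rho$ equal to 1 on $[0,\frac14]$ and 0 on $[\frac12,\infty)$. Split $g=g_1+g_2$, where $g_1(x)=g(x)\rho(x/x_h)$.

- On the support of $g_1$ we have $|\varphi_h'|\ge|h|/2$. Two integrations by parts bound its contribution by $O(T^{-2}h^{-2})$.
- On the support of $g_2$ we have $x\ge x_h/4\ge1/4$, so $\varphi_h''$ is bounded below by a positive constant. Van der Corput's lemma [16, Ch. VIII, §1] bounds its contribution by $O(T^{-1/2}\int|g_2'|)$. By rapid decay, this is $O(T^{-1/2}h^{-2})$.

This proves the claim.

**Step 2: stationary phase.** For fixed $h\le0$, one integration by parts gives $I_h=O(1/T)$. For fixed $h\ge1$, the only stationary point is $x_h$. Put $\lambda_h=h^{k/(k-1)}$ and $\eta=1-1/k$. Stationary phase gives
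$$\sqrt T\,I_h(T)=b_h\lambda_h^j\,e(-\eta T\lambda_h)+o(1),\qquad b_h=\frac{e(1/8)\exp(-\lambda_h)}{\sqrt{\varphi_h''(x_h)}}\ne0.$$
By dominated convergence, as $T\to\infty$,
$$T^{-kj-1/2}D^j\theta(q_T)=W_j(T)+o(1),\qquad W_j(T)=\sum_{h\ge1}b_h\lambda_h^j\,e(-\eta T\lambda_h).$$

Give $X_j$ the weight $kj+\frac12$, and let $P_0$ be the part of $P$ of greatest weight. The $W_j$ are bounded, so $P_0(W_1(T),\dots,W_J(T))\to0$. This function is an absolutely convergent series $\sum_\lambda C_\lambda\,e(-\eta T\lambda)$ with distinct frequencies $\lambda$. Each $C_\lambda$ is the mean value over $[1,\infty)$ of the function times $e(\eta T\lambda)$. Hence every $C_\lambda$ is zero.

**Step 3: independent frequencies.** Let $m\ge1$ be the ordinary degree of $P_0$. Let $\Phi\neq0$ be the symmetric $m$-linear form attached to its homogeneous part of degree $m$.

By Besicovitch's theorem [17], the positive $(k-1)$th roots of the $(k-1)$th-power-free positive integers are linearly independent over $\mathbb Q$. If $h=h's^{k-1}$, then $\lambda_h=s^kh'\cdot(h')^{1/(k-1)}$. Because $k\ge3$, primes are $(k-1)$th-power-free. So for distinct primes $p_1,\dots,p_m$, the number $\lambda=\lambda_{p_1}+\dots+\lambda_{p_m}$ is a sum of numbers $\lambda_h$ in only one way, up to order. Therefore
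$$0=C_\lambda=m!\,b_{p_1}\cdots b_{p_m}\,\Phi(\mathbf v_{p_1},\dots,\mathbf v_{p_m}),\qquad \mathbf v_p=(\lambda_p,\lambda_p^2,\dots,\lambda_p^J).$$

Take $m$ disjoint sets of $J$ primes, and let $p_i$ range over the $i$th set. By the Vandermonde determinant, the vectors $\mathbf v_p$ from each set form a basis of $\mathbb C^J$. So $\Phi=0$, a contradiction. ∎
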